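\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title[Non-ergodicity without conjugate points]{A smooth surface without conjugate points whose geodesic flow is not ergodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed orientable surface of sufficiently large genus we construct a $C^\infty$ Riemannian metric without conjugate points whose geodesic flow is not ergodic for the Liouville measure. A positive measure set of geodesics avoids an open subset of the surface, has zero Lyapunov exponents, and splits into uncountably many ergodic components. Thus the ergodicity theorem for nonpositively curved surfaces does not extend to surfaces without conjugate points. We also obtain a compact surface with strictly convex boundary and no conjugate points whose trapped set has positive measure.
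\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed orientable surface of genus at least two, with a $C^\infty$ Riemannian metric of curvature $K$. Denote by $\Phi^t$ the geodesic flow on $T^1M$ and by $\nu$ the Liouville measure. Three classical hypotheses on the metric are related by
$$K\le 0\ \Longrightarrow\ \text{no focal points}\ \Longrightarrow\ \text{no conjugate points}.$$
The weakest of them already makes $\Phi^t$ topologically transitive \cite{Eb}. Whether these hypotheses make it ergodic has been a central problem since the work of Pesin \cite{Pe}.

For $K\le 0$, Pesin's theory reduces the problem to showing that the flat geodesics, those along which $K\equiv 0$, form a null set. Wu \cite{Wu} proved this when $\{K<0\}$ has finitely many components, and Wu, Liu and Wang \cite{WLW} extended his result to surfaces without focal points. Recently F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RRW} proved ergodicity for all smooth surfaces with $K\le 0$, and announced work on the case of no focal points. For surfaces without conjugate points, ergodicity is known under additional assumptions on the Green bundles and on the singular geodesics \cite{Wu2}. The general question has remained open (see \cite[Section 4]{Liu}):

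\begin{question}\label{Q}
If $M$ has no conjugate points, is $\Phi^t$ ergodic with respect to $\nu$?
\end{question}

We show that the answer is no.

\begin{theorem}\label{Main}
Every closed orientable surface of sufficiently large genus carries a $C^\infty$ Riemannian metric without conjugate points whose geodesic flow is not ergodic with respect to the Liouville measure.
\end{theorem}

Ergodicity fails in a strong way.

\begin{theorem}\label{A}
The metric in Theorem \ref{Main} can be chosen so that there are disjoint invariant Borel sets $\Lambda,\mathcal R\subset T^1M$ with the following properties.
\begin{enumerate}
\item $\nu(\Lambda)>0$, and some nonempty open subset of $M$ meets no geodesic tangent to $\Lambda$.
\item There is an invariant Borel function $\tau:\Lambda\to[-1,1]$ with absolutely continuous distribution. In particular, $\Lambda$ contains no ergodic component of positive measure.
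\item Almost everywhere on $\Lambda$, the two Green bundles coincide and all Lyapunov exponents vanish.
\item $\mathcal R$ is open and dense, and almost everywhere on $\mathcal R$ there is a positive Lyapunov exponent.
\end{enumerate}
\end{theorem}

So without conjugate points the counterpart of the set of flat geodesics can have positive measure, and it need not be true that almost every geodesic is dense. Coexistence of the kind in (3) and (4) was studied for higher dimensional systems in \cite{HPT,CHPZ}.

In lens rigidity a main step is often to prove that the trapped geodesics form a null set (see \cite{CH}). Our construction shows that the absence of conjugate points does not suffice for this.

\begin{theorem}\label{B}
There is a compact $C^\infty$ Riemannian surface with strictly convex boundary and no conjugate points, in which the unit vectors whose geodesics never reach the boundary have positive Liouville measure.
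\end{theorem}

The closest earlier examples are those of Gulliver \cite{Gu}, which have focal points but no conjugate points, of Ballmann, Brin and Burns \cite{BBB}, whose Green bundles are discontinuous, and of Burns \cite{Bu}, for which the flat strip theorem fails. From them we take the idea of surrounding a little positive curvature by much negative curvature. We also use Zoll's observation that an odd change in the profile of a surface of revolution does not affect the total turning of its geodesics \cite[Chapter 4]{Be}. The mechanism that traps the geodesics is modelled on arrays of corner reflectors and on the spin echo in physics.

Section 2 collects three elementary tools. Section 3 constructs a surface with boundary on which a positive measure set of trajectories is trapped. In Section 4 we close it up, prove the theorems, and state a remaining question.

\section{Preliminaries}

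\subsection{The index form}
For an arc $\gamma|_J$ of a unit speed geodesic and a Lipschitz function $f$ on $J$, put
$$Q_J(f)=\int_J \bigl(f'^2-K(\gamma)f^2\bigr).$$
We call the arc \emph{nonnegative} if $Q_J(f)\ge0$ for all such $f$, with no boundary condition.

\begin{lemma}\label{index}
Let $Z$ be a closed subset of a Riemannian surface, with $K\le0$ outside $Z$. Suppose that every maximal geodesic arc in $Z$ is compact and nonnegative. Then there are no conjugate points.
\end{lemma}

\begin{proof}
Let $f$ have compact support along a geodesic. Each maximal arc in $Z$ contributes a nonnegative amount to $Q(f)$, and at almost every other time the integrand is nonnegative. So $Q(f)\ge0$. A geodesic containing a pair of conjugate points in its interior would carry an $f$ with $Q(f)<0$.
\end{proof}

On a closed surface without conjugate points, the solutions of $J''+KJ=0$ with $J(0)=1$, $J(T)=0$ converge as $T\to+\infty$ and as $T\to-\infty$. The limits $J^s$ and $J^u$ have no zeros and span the stable and unstable Green bundles. The slopes $r^s=(J^s)'(0)$ and $r^u=(J^u)'(0)$ are bounded measurable functions on $T^1M$ \cite{Gr}. Since Jacobi fields minimize $Q$,
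\begin{equation}\label{e:green}
r^u=\lim_{T\to+\infty}\min\{Q_{[-T,0]}(f):f(-T)=0,\ f(0)=1\},
\end{equation}
and $-r^s$ is given by the same formula on $[0,T]$.

\subsection{Lines and folds}
In a Euclidean chart $(t,y)$, we write $(\theta,s)$ for the line
$$-t\sin\theta+y\cos\theta=s,\qquad |\theta|<\pi/2.$$
A ray may run along it to the right or to the left. An orientation preserving change of Euclidean chart acts by
\begin{equation}\label{e:motion}
(\theta,s)\mapsto(\theta+\kappa,\ s+c_1\cos\theta+c_2\sin\theta).
\end{equation}
When we describe a ray crossing a geodesic segment in a flat region, we use the chart in which the segment is vertical and centred at the origin.

To \emph{fold} a boundary segment of a flat surface is to glue it to itself by $y\mapsto -y$. Near the midpoint the result is $\R^2/\{\pm1\}$, a cone of angle $\pi$. A \emph{trajectory} is a curve that is locally a geodesic or the image of a straight line in such a cone. A trajectory that reaches a fold along $(\theta,s)$ leaves it along $(\theta,-s)$, moving in the opposite direction.

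In a metric $G(t,y)^2dt^2+dy^2$ we have $G_{yy}=-KG$. If $\alpha$ is the angle of a unit vector with $\partial_t$, the geodesic equations are
\begin{equation}\label{e:geod}
\dot t=\frac{\cos\alpha}{G},\qquad \dot y=\sin\alpha,\qquad \dot\alpha=\frac{G_y}{G}\cos\alpha .
\end{equation}

\subsection{Discrepancy}
Write $\|\xi\|$ for the distance from $\xi$ to $\mathbb Z$, and $\langle\xi\rangle=\xi-\lfloor\xi\rfloor-\frac12$. For an integer $L\ge2$ let
$$\Delta_L(\varphi)=1+\sum_{q=1}^L\frac1q\min\bigl(L,\|2q\varphi\|^{-1}\bigr).$$

\begin{lemma}\label{disc}
There is an absolute constant $C$ such that $\int_0^1\Delta_L\le C\log^2L$ and, for all $\xi,\varphi\in\R$, all $N\le L$ and all arcs $I\subset\R/\mathbb Z$,
$$\Bigl|\#\{0\le i<N:\xi+2i\varphi\in I\}-N|I|\Bigr|+\Bigl|\sum_{0\le i<N}\langle\xi+2i\varphi\rangle\Bigr|\le C\Delta_L(\varphi).$$
\end{lemma}

\begin{proof}
Each minimum has integral $O(\log L)$. The second estimate follows from the inequalities of Erd\H os--Tur\'an and Koksma \cite[Chapter 2, Theorems 2.5 and 5.1]{KN}, since $|\sum_{i<N}e^{4\pi\sqrt{-1}\,qi\varphi}|\le\min(L,\|2q\varphi\|^{-1})$.
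\end{proof}

\section{Main Construction}

We first describe the idea. A fold acts as a corner reflector: it reverses a beam of parallel rays and reflects its cross-section. An array of very narrow reflectors therefore sends each ray back almost along its own path. A ray enclosed by such an array retraces one safe path many times, with a slowly accumulating error. Before the error matters, the ray passes through a small window in the array and meets a much finer array. It then retraces the whole of its longer history, and so on.

To realize infinitely many arrays in one smooth metric, we magnify each window until the beam is far wider than its angular spread. Extremely weak prisms then cut the beam into pieces, and the tiny deflection of a piece serves as an address that determines its route. Magnification and routing are both done by a single fixed \emph{telescope}, which contains all the positive curvature.

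Throughout, $\lambda=100$.

\subsection{The telescope}

\begin{lemma}\label{telescope}
There is a smooth Riemannian rectangle $T$, flat near its boundary, whose left and right sides are geodesic segments of length at least $20$, with the following properties.
\begin{enumerate}
\item There are $\theta_0>0$ and a smooth function $q$ with $q(0)=0$ such that a ray entering the left side along $(\theta,s)$, with $|\theta|\le\theta_0$ and $|s|\le5$, leaves the right side along
$$\bigl(\lambda\theta,\ \lambda^{-1}s+q(\theta)\bigr).$$
These rays stay away from the other two sides. Along each of them, the normal Jacobi field obtained by varying $s$ has no zero.
\item There is a closed disc $Z$ in the interior of $T$ such that $K\le0$ outside $Z$, and every maximal geodesic arc in $Z$ is compact and nonnegative. The rays in (1) meet only zero curvature outside $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
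\emph{Step 1: the transfer law.} Let $c=99/101$. Let $\chi(\rho)\in[0,1]$ be smooth, equal to $0$ for $\rho\le2$ and to $1$ for $\rho\ge3$. On $(0,\infty)\times\R$, with the half-line $[2,\infty)\times\{0\}$ removed, consider the smooth metric
$$g_0=\bigl(1-c\,\chi(\rho)\operatorname{sgn}\psi\bigr)^2d\rho^2+\rho^2d\psi^2 .$$
Take the geodesics on which $\psi$ increases and $\rho$ attains its minimum $p$ near the point $(1,0)$. They satisfy $\rho^2\dot\psi=p$. Let $\psi_-$ and $\psi_+$ be the limits of $\psi$ in the past and in the future. On the incoming and outgoing halves, respectively,
\begin{equation}\label{e:clairaut}
\psi=\psi_-+\int_\rho^\infty\frac{(1+c\chi(R))\,p\,dR}{R\sqrt{R^2-p^2}},\qquad
\psi=\psi_+-\int_\rho^\infty\frac{(1-c\chi(R))\,p\,dR}{R\sqrt{R^2-p^2}} .
\end{equation}
At $\rho=p$ the terms with $\chi$ cancel in the difference, so $\psi_+-\psi_-=\pi$.

Put $\Gamma_\mp=1\pm c$, so that $\Gamma_-/\Gamma_+=\lambda$. The two regions $\rho\ge3$ are flat, with polar coordinates $(\Gamma_\mp\rho,\psi/\Gamma_\mp)$. In them our geodesic is a line with direction $\psi_\mp/\Gamma_\mp+\mathrm{const}$, at distance $\Gamma_\mp p$ from the pole. Hence differences of directions are multiplied by $\lambda$ and distances from the pole by $\lambda^{-1}$. Let $\gamma$ be the geodesic with turning point $(1,0)$. By \eqref{e:motion}, in charts centred on $\gamma$ and aligned with it we get the transfer law in (1).

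Varying $s$ means varying $p$ with $\psi_\pm$ fixed. The integrals in \eqref{e:clairaut} have positive $p$-derivative, so this variation is transverse to the geodesic where $\rho>p$. At the turning point its normal component is $\pm1$. So the Jacobi field has no zero.

After rescaling, a thin strip along $\gamma$ has Fermi coordinates in which $g_0=G_0^2dt^2+dy^2$, $|t|\le4$, and in which the curvature $K_0$ vanishes and $G_0=1$ for $|t|\ge1$. The logarithmic derivative of the above Jacobi fields is a smooth function $r(t,y,\alpha)$, defined for $|y|,|\alpha|\le\alpha_0$. If $X_0$ is the geodesic vector field of $g_0$, then
$$X_0r+r^2+K_0=0,\qquad r=0\ \text{ for }|t|\ge1 .$$
Let $C_0$ bound $|K_0|$, $|r|$ and the first derivatives of $r$.

\emph{Step 2: walls.} We choose $A$ large in terms of $C_0$, and then $w$ small in terms of $A$. Let $B(y)=AB_1(|y|/w)$, where $B_1\ge0$ is smooth, vanishes outside $(1,5)$, is nondecreasing on $[1,2]$ and equals $1$ on $[2,4]$. Let $b_1(t)$ and $\chi_1(y)$ be smooth cut-offs with values in $[0,1]$. Here $b_1=1$ on $[-2,2]$ and $b_1$ is supported in $(-3,3)$, while $\chi_1=1$ on $[-3w,3w]$ and $\chi_1$ is supported in $(-4w,4w)$. On $T=[-4,4]\times[-6w,6w]$ take the metric $G^2dt^2+dy^2$ with $G(t,0)=1$, $G_y(t,0)=0$ and curvature
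$$K=\chi_1(y)K_0(t,y)-b_1(t)B(y).$$
It equals $g_0$ for $|y|\le w$. Put $Z=[-2,2]\times[-3w,3w]$. Then $K=K_0-B$ in $Z$, and $K\le0$ outside $[-1,1]\times[-2w,2w]$. For small $w$, $G$ is close to $1$, and by \eqref{e:geod} geodesics in $Z$ satisfy
\begin{equation}\label{e:acc}
|\ddot y|\le7Aw.
\end{equation}
In $Z$ we have $(G-G_0)_{yy}+K_0(G-G_0)=BG$, and $B$ is nondecreasing in $|y|$. Hence $G-G_0$ and $(G-G_0)_y$ are $O(wB(y))$. By \eqref{e:geod}, the new geodesic vector field $X$ satisfies, for small $w$,
\begin{equation}\label{e:riccati}
Xr+r^2+K\le-B/2\qquad\text{on }Z\cap\{|\alpha|\le\alpha_0\}.
\end{equation}
Let $l_0=(14A)^{-1/2}$, and let $\gamma|_J$ be a maximal geodesic arc in $Z$, of length $l$.

\emph{Step 3: short arcs.} Suppose $l\le l_0$. We may assume that the arc meets $[-1,1]\times[-2w,2w]$. Then both its ends lie on $|y|=3w$, and $V=\max|\dot y|\ge w/l$. By \eqref{e:acc}, $\dot y$ varies by at most $7Awl\le V/2$. So $y$ runs monotonically from one side of $Z$ to the other, and $l\le12w/V$. The set $J'\subset J$ of times with $|y|\ge2w$ has measure at least $2w/V\ge l/6$. Therefore
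$$l\sup f^2\le12\int_{J'}f^2+2l^2\int_Jf'^2,$$
and for large $A$
$$\int_JKf^2\le(12C_0-A)\int_{J'}f^2+2C_0l^2\int_Jf'^2\le\int_Jf'^2 .$$

\emph{Step 4: long arcs.} Suppose $l_0<l\le\infty$. The mean value theorem and \eqref{e:acc} give
$$|\dot y|\le6w/l_0+7Awl_0\le25\sqrt A\,w$$
along the whole arc. After reversing it if necessary, we have $|\alpha|\le\alpha_0$ and $\dot t\ge1/2$. In particular $l<\infty$. By \eqref{e:riccati},
\begin{align*}
Q_J(f)&=\int_J(f'-rf)^2-\int_J(Xr+r^2+K)f^2+\bigl[rf^2\bigr]_{\partial J}\\
&\ge\int_J(f'-rf)^2+\frac12\int_JBf^2+\bigl[rf^2\bigr]_{\partial J}.
\end{align*}
At an end with $|t|=2$ the boundary term vanishes. At an end with $|y|=3w$, let $J'$ be the adjacent interval of length $d=1/(25\sqrt A)<l/2$. We have $B=A$ on $J'$, and the boundary term has absolute value at most
$$C_0\Bigl(\frac2d+4dC_0^2\Bigr)\int_{J'}f^2+4dC_0\int_{J'}(f'-rf)^2\le\frac A2\int_{J'}f^2+\int_{J'}(f'-rf)^2$$
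for large $A$. Thus $Q_J(f)\ge0$.

Rays entering with small $|\theta|$ and $|s|$ stay in $|y|<w$, where Step 1 applies. A final dilation of the metric gives the sizes in the statement.
\end{proof}

\subsection{The surface with boundary}
Choose $D$ large, and put
$$\beta=10/D,\qquad\vartheta_0=1/(2D).$$
We require that $\vartheta_0\le\theta_0$, and that $|q|\le1/20$ on $[-\vartheta_0,\vartheta_0]$.

For $d=0,1,2$, let $\Sigma_d\subset\R^2$ be the segment of length $2$ centred at $D(\cos d\beta,\sin d\beta)$ and perpendicular to that vector. Let $H$ be the convex hull of $\{0\}\times[-1,1]$ and $\Sigma_0,\Sigma_1,\Sigma_2$. These four segments are disjoint sides of $H$.

Let $b\ge0$ be smooth, supported in $[\frac12,\frac32]$, with $\int b=1$. Let $W=[0,2]\times[-1,1]$, with the metric
$$\bigl(1+b(t)u(y)\bigr)^2dt^2+dy^2 .$$
The function $u$ is constructed in the next subsection. It will be smooth and convex, zero for $y\le0$, and affine for $y\ge\frac12$. So $K\le0$ on $W$, and $W$ is flat near its boundary. Denote the left and right sides of $W$ by $\Sigma$ and $\Sigma'$.

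We form an oriented surface $N$ from $T$, $H$ and $W$. All gluings are isometric and match the left-to-right directions.
\begin{itemize}
\item Glue the side $\{0\}\times[-1,1]$ of $H$ to the middle of the right side of $T$.
\item Glue $\Sigma_0$, $\Sigma'$, $\Sigma_1$ to the segments of the left side of $T$ centred at $y=-4,\ 0,\ 4$, respectively.
\item Fold $\Sigma_2$, and fold $\Sigma$.
\end{itemize}
The top of $W$ and the top and bottom of $T$ lie in flat regions, and we replace them by nearby broken geodesics. Then $N$ is compact, $\chi(N)=-1$, and $\partial N$ is a union of geodesic segments near which $N$ is flat. The only interior singular points are the two centres of the folds.

A \emph{word} of length $k$ is a sequence $\omega=d_1\dots d_k$ with $d_k=2$ and $d_i\in\{0,1\}$ for $i<k$. Put $\theta_\omega=\beta\sum_id_i\lambda^{-i}$. From now on, $C$ and the constants in $O(\cdot)$ depend only on $T$, $D$ and $b$.

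\begin{lemma}\label{router}
Let $\omega$ have length $k$, and let $|\vartheta|\le\vartheta_0$ and $|s|\le\frac12$. The ray crossing $\Sigma'$ to the right along $(\theta_\omega+\lambda^{-k}\vartheta,\,s)$ passes $k$ times through $T$ and $H$. It then reaches $\Sigma_2$ along
$$\bigl(\vartheta,\ \lambda^{-k}s+F_\omega(\vartheta)\bigr),$$
where $F_\omega$ is smooth and
$$|\lambda^{-k}s+F_\omega(\vartheta)-D\sin\vartheta|\le\tfrac1{10},\qquad|F_\omega'|\le C.$$
All these rays stay at a uniformly positive distance from $\partial N$.
\end{lemma}

\begin{proof}
Put $\vartheta_k=\vartheta$ and $\vartheta_{i-1}=(d_i\beta+\vartheta_i)/\lambda$. Then $|\vartheta_i|\le\vartheta_0$ for all $i\le k$, and the initial angle of the ray is the last term of this recursion. Suppose that at its $i$-th passage the ray enters $T$ with the angle $\theta=(d_i\beta+\vartheta_i)/\lambda$, along $(\theta,\tilde s)$ with $|\tilde s|\le5$. It leaves $T$ in the direction $d_i\beta+\vartheta_i$. In the chart of $\Sigma_{d_i}$ its line is $(\vartheta_i,s_i)$, where
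$$s_i=\lambda^{-1}\tilde s+q(\theta)+D\sin\vartheta_i .$$
So $|s_i-D\sin\vartheta_i|\le0.1$ and $|s_i|\le0.6$, and the ray crosses $\Sigma_{d_i}$ away from its ends. If $i<k$, it re-enters $T$ along $(\vartheta_i,s_i\pm4\cos\vartheta_i)$, and the induction continues.

Each passage divides $s$ by $\lambda$ and adds a function of $\vartheta$ with bounded derivative. Summing a geometric series gives $|F'_\omega|\le C$. The last assertion holds because $H$ is convex and the rays cross the glued sides away from their ends.
\end{proof}

Where $u$ is affine, $W$ acts as a prism.

\begin{lemma}\label{prism}
Let $\eta$ be small and $|\theta|,|\kappa|\le\eta$. Suppose that, on the $C\eta$-neighbourhood of $s$, $u$ has values in $[0,1]$ and agrees with an affine function of slope $\kappa$. Then the ray leaving $\Sigma$ along $(\theta,s)$ keeps $y$ in this neighbourhood and reaches $\Sigma'$ along
$$(\theta+\kappa,\ s+\zeta(\theta)),\qquad|\zeta(\theta)|\le C\eta,\quad|\zeta'(\theta)|\le C .$$
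The function $\zeta$ depends only on the affine function, and does so continuously.
\end{lemma}

\begin{proof}
By \eqref{e:geod}, $d\alpha/dt=\kappa b(t)$ and $dy/dt=O(\eta)$. The strip containing the ray is flat, simply connected and of bounded diameter. So the charts at its two ends are related as in \eqref{e:motion}, with bounded $c_1,c_2$.
\end{proof}

\subsection{Mirrors and windows}
Fix a large integer $n_0$. For $n\ge n_0$ put
\begin{gather*}
\ell_n=\lambda^{-n^3},\qquad m_n=n^{-11}\ell_n,\qquad\delta_n=n^{-19}\ell_n,\qquad\varepsilon_n=\lambda^{-3n^3/2},\\
\mu_n=\lambda^{n^3-n^2},\qquad k_n=\lfloor n^{5/2}\rfloor,\qquad\eta_n=\mu_nm_{n+1}/4 .
\end{gather*}
Here $\ell_n$ is the half-width of a window of the previous level, $m_n$ is a safety margin, $\delta_n$ is the period of the array, and $\mu_n$ is the magnification. Note that $\mu_n\ell_n=\lambda^{-n^2}$, and that $\mu_{n+1}/\mu_n=\lambda^{e_n}$ with $e_n=3n^2+n$. The basic ordering of scales is
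\begin{equation}\label{e:scales}
\eta_n\ge\lambda^{-5n^2},\qquad n^2\ll k_n\ll n^3 .
\end{equation}

We build a rooted tree. The root $o$ has level $n_0$. A node $v$ of level $n$ carries two numbers $\theta_v$ and $c_v>0$. For $|\tau|\le1$ and $|x|\le2\ell_n$ consider, in the chart of $\Sigma$, the line
$$\bigl(\theta_v+\tau/\mu_n,\ c_v+\mu_nx\bigr).$$
Its unit vector on $\Sigma$ pointing to the right is the \emph{arrival} $(v,\tau,x)$. The opposite vector is the \emph{departure} $(v,\tau,x)$.

The construction at level $n$ depends on an \emph{offset} $a_n\in[0,\delta_n)$. The \emph{windows} are the intervals with centres in $a_n+\delta_n\mathbb Z$ and half-length $\ell_{n+1}$. The \emph{mirrors} are the intervals between consecutive windows. A \emph{piece} of level $n$ is a pair $(v,I)$, where $v$ has level $n$ and $I\subset[-2\ell_n,2\ell_n]$ is a window or a mirror. We write $x_I$ for the centre of $I$. Each window piece $(v,I)$ gives one child of $v$, and there are no other children.

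There are at most $n^{20n}$ nodes of level $n$, and fewer than $2^{k_n}$ pieces. We number the nodes of level $n$ by $i=1,2,\dots$ and give the $i$-th node the centre
$$c_v=2^{-n}+5i\lambda^{-n^2}.$$
The intervals $c_v+\mu_n[-2\ell_n,2\ell_n]$ are then disjoint and lie in $[2^{-n},\frac542^{-n}]$.

\begin{proposition}\label{links}
For any offsets $(a_n)$ there are angles $\theta_v$ and a function $u$ as above such that $N$ contains the following trajectory arcs, for all $|\tau|\le1$.
\begin{enumerate}
\item[(R)] For $|x|\le\ell_{n_0}$, an arc from the departure $(o,\tau,x)$ to the arrival $(o,\tau,-x+e)$.
\item[(M)] For each mirror piece $(v,I)$ of level $n$, an arc from the arrival $(v,\tau,x)$ to the departure $(v,\tau,2x_I-x+e)$.
\item[(W)] For each window piece $(v,I)$ of level $n$, with child $v'$, an arc from the arrival $(v,\tau,x)$ to the arrival $(v',\tau,x-x_I+e)$.
\end{enumerate}
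In (M) and (W), $x$ is any point of $I$ at distance at least $m_{n+1}$ from $\partial I$. Each error $e$ is a continuous function of $\tau$, independent of $x$, with $|e|\le\varepsilon_n$ (where $n=n_0$ in (R)). The errors in (R) do not depend on the offsets, and those of level $n$ depend only on $a_{n_0},\dots,a_n$.

These arcs meet $\Sigma$ only at their ends, have length at least $1$, stay at a uniformly positive distance from $\partial N$, and meet only zero curvature outside $Z$.
\end{proposition}

We call these arcs, traversed in either direction, \emph{links}.

\begin{proof}
We construct the angles inductively, with
\begin{equation}\label{e:angle}
|\theta_v|\le\lambda^{-5k_n/2}\qquad\text{at level }n .
\end{equation}
At the same time we attach an affine function to each piece. The function $u$ is assembled from these in Step 4.

\emph{Step 1: the root.} Let $k=3k_{n_0}$ and $\omega=0^{k-1}2$. Consider the ray leaving $\Sigma$ to the right along $(\theta_\omega+\lambda^{-k}\vartheta,\,-c_o)$. It crosses the Euclidean half $y<0$ of $W$. By Lemma \ref{router}, it reaches $\Sigma_2$ along a line $(\vartheta,s)$ with $|s-D\sin\vartheta|\le\frac1{10}$. At $\vartheta=\pm\vartheta_0/2$ the quantity $D\sin\vartheta$ is close to $\pm\frac14$. So $s=0$ for some $|\vartheta|<\vartheta_0/2$. For this $\vartheta$ put $\theta_o=\theta_\omega+\lambda^{-k}\vartheta$.

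\emph{Step 2: aiming the pieces of level $n$.} Number the pieces $(v,I)$ by $j=0,1,\dots$ in the order of their \emph{images} $c_v+\mu_nI$. Give the $j$-th piece the word
$$\omega_j=0^{k_n-1}1\ \,[\,j\text{ written with }k_n\text{ binary digits}\,]\ \,0^{k_n-1}2,$$
of length $k=3k_n$. Then $\theta_{\omega_{j+1}}-\theta_{\omega_j}\ge\frac12\beta\lambda^{-2k_n}$. We treat the pieces in order. Given $|\vartheta|\le\vartheta_0/2$, let $u_j$ be the affine function of slope
$$\kappa_j=\theta_{\omega_j}+\lambda^{-k}\vartheta-\theta_v$$
normalized as follows. For $j=0$ it vanishes at $z_n=\frac342^{-n}$. For $j>0$ it agrees with $u_{j-1}$ at the right end of the previous image. By \eqref{e:angle}, whatever values of $\vartheta$ are chosen,
\begin{equation}\label{e:slopes}
\tfrac12\beta\lambda^{-k_n}\le\kappa_0<\kappa_1<\dots\le3\beta\lambda^{-k_n}.
\end{equation}
Assume that $u=u_j$ near the centre of the $j$-th image. By Lemmas \ref{prism} and \ref{router}, the arrival $(v,0,x_I)$ then leads to $\Sigma_2$ along a line $(\vartheta,S(\vartheta))$. Here $S$ is continuous and $|S(\vartheta)-D\sin\vartheta|\le\frac1{10}$.

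If $I$ is a mirror, choose $\vartheta=\vartheta^j$ with $S(\vartheta^j)=0$, as in Step 1.

If $I$ is a window with child $v'$, let $k^*=k+e_n$ and $\omega^*=0^{k^*-1}2$. The ray leaving $\Sigma$ to the right along $(\theta_{\omega^*}+\lambda^{-k^*}\vartheta,\,-c_{v'})$ stays in $y<0$ while in $W$. It reaches $\Sigma_2$ along a line $(\vartheta,S^*(\vartheta))$, and $S^*$ obeys the same estimate as $S$. Choose $\vartheta^j$ with
$$S(\vartheta^j)+S^*(\vartheta^j)=0,$$
and put $\theta_{v'}=\theta_{\omega^*}+\lambda^{-k^*}\vartheta^j$. This angle is $O(\lambda^{-3k_n})$, so \eqref{e:angle} holds at level $n+1$.

\emph{Step 3: the links.} Assume that $u=u_j$ on the $j$-th image, except within $\eta_n$ of its ends. Put $\sigma=\tau/\mu_n$ and $h=\mu_n(x-x_I)$. By \eqref{e:scales} we have $\lambda^k|\sigma|<\vartheta_0/2$. Also, in $W$ the coordinate $y$ of the ray varies by $O(\lambda^{-k_n})$, which is less than $\eta_n$. So Lemmas \ref{prism} and \ref{router} apply whenever $x\in I$ is at distance at least $m_{n+1}/2$ from $\partial I$. The arrival $(v,\tau,x)$ leads to $\Sigma_2$ along
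\begin{equation}\label{e:out}
\bigl(\vartheta^j+\lambda^k\sigma,\ S(\vartheta^j)+\lambda^{-k}h+O(\lambda^k|\sigma|)\bigr),
\end{equation}
and the error term does not depend on $h$. The fold changes the sign of the second coordinate and reverses the motion.

For a mirror, $S(\vartheta^j)=0$. So the new line is again of the form \eqref{e:out}, with the same $\sigma$ and with $h$ replaced by $-h+O(\lambda^{2k}|\sigma|)$. The trajectory follows the corresponding ray backwards. This gives (M), with
$$|e|\le C\lambda^{6k_n}\mu_n^{-2}\le\varepsilon_n<m_{n+1}/2 .$$

For a window, the ray leaving $\Sigma$ along $(\theta_{v'}+\sigma^*,\,-c_{v'}-h^*)$ reaches $\Sigma_2$ along
$$\bigl(\vartheta^j+\lambda^{k^*}\sigma^*,\ S^*(\vartheta^j)-\lambda^{-k^*}h^*+O(\lambda^{k^*}|\sigma^*|)\bigr).$$
This is the folded line of \eqref{e:out} when
$$\sigma^*=\lambda^{-e_n}\sigma=\tau/\mu_{n+1},\qquad h^*=\lambda^{e_n}h+O(\lambda^{k+k^*}|\sigma|).$$
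The trajectory follows this ray backwards to $\Sigma$. The fold $\Sigma$ sends it to the right along $(\theta_{v'}+\sigma^*,\,c_{v'}+h^*)$. Dividing $h^*$ by $\mu_{n+1}$ gives (W), again with $|e|\le C\lambda^{6k_n}\mu_n^{-2}$.

A departure from the root is first folded at $\Sigma$ onto a ray near that of Step 1. It returns as in the case of a mirror, and is folded at $\Sigma$ once more. This gives (R).

\emph{Step 4: the function $u$.} By \eqref{e:slopes}, the functions $u_j$ of level $n$ join into a convex piecewise affine function. The last function of level $n+1$ is positive and $O(\lambda^{-k_{n+1}})$ on $[z_n,1]$. It therefore meets the first function of level $n$ at a point between $z_n$ and $z_n+O(\lambda^{k_n-k_{n+1}})$. Since $k_{n+1}-k_n\gg n$, this point is less than $\frac452^{-n}$, and the slope increases there.

So all the levels join into one convex function on $(0,1]$, which we extend by $0$ for $y\le0$. Round each corner of level $n$, including the one near $z_n$, by convolving with an even mollifier supported in $[-\eta_n,\eta_n]$. These corners are more than $4\eta_n$ apart. The resulting function $u$ is convex and satisfies the assumption of Step 3. On $[z_n,z_{n-1}]$, away from the corner of level $n-1$, we have for $i\ge1$
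$$|u^{(i)}|\le C_i\,\lambda^{-k_n}\eta_n^{1-i}\le C_i\,\lambda^{-k_n+5in^2}.$$
For each $i$ this tends to $0$ as $n\to\infty$. Every rounded corner is covered by the estimate of its own level, so all derivatives of $u$ tend to $0$ as $y\downarrow0$. Hence $u$ is $C^\infty$.

The remaining assertions are clear from the description of the arcs and from Lemmas \ref{telescope} and \ref{router}.
\end{proof}

\subsection{Choice of the offsets}
A \emph{chain} is a trajectory arc that is a concatenation of links. Put $E_{n_0}=[-1,1]\times[-\ell_{n_0}/2,\ell_{n_0}/2]$.

\begin{proposition}\label{survive}
The offsets can be chosen so that, for all $(\tau,x)$ in a compact set $E\subset E_{n_0}$ of positive area, the trajectory through the arrival $(o,\tau,x)$ is a bi-infinite chain.
\end{proposition}

\begin{proof}
We choose the offsets one at a time. We also choose decreasing Borel sets $E_n$, with $|E_{n+1}|\ge(1-Cn^{-3})|E_n|$, whose points $(\tau,x)$ have the following property.

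\smallskip
\noindent$(P_n)$ \emph{There are nodes $v^\pm$ of level $n$ and numbers $x^\pm\in[-\ell_n,\ell_n]$ with the following property. For every $|h|\le m_n$, the arrival $(o,\tau,x+h)$ lies on a chain from the departure $(v^-,\tau,x^--h)$ to the arrival $(v^+,\tau,x^++h)$. This chain consists of links (R) and of links of level less than $n$.}
\smallskip

The data $v^\pm,x^\pm$ will be Borel functions on $E_n$ that depend only on the offsets of level less than $n$. Property $(P_{n_0})$ is given by the link (R).

Suppose that $E_n$ has been constructed, and fix $(\tau,x)\in E_n$. We omit $\tau$ from the notation and write $\delta=\delta_n$, $a=a_n$, $c=x^++x^-$. Using the chains of $(P_n)$ in both directions, we get:
\begin{equation}\label{e:return}
\text{if }|x'-x^\pm|\le m_n,\text{ the departure }(v^\pm,x')\text{ leads to the arrival }(v^\mp,c-x').
\end{equation}
Put
$$\xi^\pm=\frac{x^\pm-a}{\delta},\qquad\varphi=\frac{c-2a}{\delta},\qquad\rho=\frac{\ell_{n+1}}{\delta},\qquad L=\lceil n^8/\rho\rceil .$$
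A point $x'$ lies in a window exactly when $\|(x'-a)/\delta\|\le\rho$. Note that $\log L\le Cn^2$ and $(L+1)\varepsilon_n\le m_{n+1}$. Call $a$ \emph{good} for $(\tau,x)$ if
\begin{enumerate}
\item[(i)] $\Delta_L(\varphi)\le n^7$;
\item[(ii)] for $0\le i\le L$, both $\xi^++i\varphi$ and $\xi^-+i\varphi$ are at distance more than $3m_{n+1}/\delta$ from $\{-\rho,\rho\}+\mathbb Z$.
\end{enumerate}
Let $a$ be uniformly distributed in $[0,\delta)$. Then $\varphi$ is uniformly distributed modulo $1$, and so is each $\xi^\pm+i\varphi=\mathrm{const}-(2i+1)a/\delta$. By Lemma \ref{disc} and Markov's inequality, (i) fails with probability at most $Cn^4/n^7$. Condition (ii) fails with probability at most
$$CLm_{n+1}/\delta\le Cn^8m_{n+1}/\ell_{n+1}\le Cn^{-3}.$$
By Fubini's theorem, some $a=a_n$ is good for all points of a Borel set $E_{n+1}\subset E_n$ of the required area. We now verify $(P_{n+1})$ on this set.

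First ignore the windows and the errors. Reflection in the nearest mirror centre takes $x'$ to $x'-2\delta\langle(x'-a)/\delta\rangle$. In view of \eqref{e:return}, define the ideal sequence of arrivals by
$$x_0=x^+,\qquad x_{i+1}=c-x_i+2\delta\langle\xi_i\rangle,\qquad\text{where }\xi_i=\frac{x_i-a}{\delta}.$$
Since $2\langle\xi\rangle\equiv2\xi$ modulo $1$, we have
$$\xi_{i+1}=\varphi-\xi_i+2\langle\xi_i\rangle\equiv\xi_i+\varphi\pmod1 .$$
Thus $\xi_i\equiv\xi^++i\varphi$. Moreover,
$$x_{i+2}-x_i=2\delta\bigl(\langle\xi_{i+1}\rangle-\langle\xi_i\rangle\bigr),\qquad|x_1-x^-|\le\delta .$$
Apply Lemma \ref{disc} separately to the even and to the odd indices. By (i), for $0\le i\le L$ we get
\begin{equation}\label{e:leak}
|x_i-x^+|\le m_n/2\quad(i\text{ even}),\qquad|x_i-x^-|\le m_n/2\quad(i\text{ odd}),
\end{equation}
because $Cn^7\delta\le m_n/2$. The same lemma shows that at least $\rho L-Cn^7>0$ of the points $x_i$ with $i<L$ lie in windows. Let $i_*$ be the first such index.

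Now follow the true trajectory from the arrival $(v^+,x^++h)$, where $|h|\le m_{n+1}$. We claim that for $i\le i_*$ it reaches, along a chain, the arrival with coordinate
$$x_i+h+e^{(i)},\qquad|e^{(i)}|\le i\varepsilon_n,$$
where $e^{(i)}$ does not depend on $h$. The node is $v^+$ for even $i$ and $v^-$ for odd $i$.

Suppose that this holds for some $i$. By (ii), the coordinate lies in the same mirror or window $I$ as $x_i$, at distance at least $m_{n+1}$ from $\partial I$. By \eqref{e:leak}, $I\subset[-2\ell_n,2\ell_n]$. If $i<i_*$, the link (M) leads to the departure with coordinate $c-(x_{i+1}+h+e^{(i+1)})$, where $|e^{(i+1)}|\le|e^{(i)}|+\varepsilon_n$. By \eqref{e:leak} and $2m_{n+1}\le m_n/2$, the rule \eqref{e:return} applies to this departure. This proves the claim.

At $i=i_*$ the link (W) leads to a node of level $n+1$. The arrival there has coordinate $\hat x^++h$, where $\hat x^+$ does not depend on $h$ and, by (ii), $|\hat x^+|\le\ell_{n+1}$.

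The reversed trajectory passes through the arrival $(v^-,x^--h)$. The same argument, with $\xi^-$ and $-h$ in place of $\xi^+$ and $h$, leads it to an arrival of level $n+1$ with coordinate $\hat x^--h$. This proves $(P_{n+1})$.

Since $\sum n^{-3}<\infty$ and $n_0$ is large, $\bigcap E_n$ has positive area. For a point of this set, each step of the induction extends the chain by at least one link at each end. So the whole trajectory is a chain. Let $E$ be a compact subset of $\bigcap E_n$ of positive area.
\end{proof}

\section{Proof of Theorem \ref{Main}}

Fix $N$ and $E$ as in Proposition \ref{survive}. We prove Theorems \ref{Main} and \ref{A} together.

\begin{proof}[Proof of Theorems \ref{Main} and \ref{A}]
\emph{The closed surface.} Double $N$ along its boundary. This gives a closed orientable surface of genus two. Its metric is smooth except at finitely many flat cone points, namely the four centres of folds and the vertices of $\partial N$.

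We use the following theorem of Bundgaard--Nielsen and Fox \cite{Fo}: a closed orientable surface of positive genus, with finitely many marked points and a prescribed order $\ge2$ at each, has a finite connected branched cover, unbranched elsewhere, whose local degree at every point over a marked point is the prescribed order. Prescribe order $2$ at the centres of the folds. At each vertex prescribe an order so large that the lifted angle exceeds $2\pi$. The lifted metric is smooth and flat over the centres of the folds, and trajectories in $N$ lift to geodesics.

The cover has some genus $g_0\ge2$. To obtain any genus $g\ge g_0$, work in a small flat disc lying over the second copy of $N$. Cut $g-g_0$ disjoint pairs of equal parallel slits in it, and glue each pair crosswise. Each pair adds one handle and two cone points of angle $4\pi$.

All cone angles now exceed $2\pi$. Near a point of angle $2\pi c$, replace the cone by a cap $d\rho^2+f(\rho)^2d\psi^2$, where $f$ is smooth and convex, $f(\rho)=\rho$ near $0$, and $f'=c$ near the rim. The caps have $K\le0$, and $K<0$ somewhere. We take them so small that they miss the lifts of all links and all copies of $Z$.

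Call the resulting smooth surface $M$, and let $\hat Z\subset M$ be the union of the finitely many disjoint copies of $Z$. Then $K\le0$ outside $\hat Z$. By Lemmas \ref{telescope}(2) and \ref{index}, $M$ has no conjugate points.

\emph{Property (1).} Let $\Lambda$ be the set of vectors tangent to the lifts of the trajectories through the arrivals $(o,\tau,x)$ with $(\tau,x)\in E$. This set is invariant and $\sigma$-compact. The arrivals at the root form a local cross-section of the flow, on which $\nu$ induces a constant multiple of $d\tau\,dx$. Hence $\nu(\Lambda)>0$. The geodesics tangent to $\Lambda$ never enter the part of $M$ over the second copy of $N$. So the complement of $\Lambda$ also has positive measure, and Theorem \ref{Main} is proved.

\emph{Property (2).} A chain meets $\Sigma$ only at the ends of its links, and links preserve $\tau$. The arrivals at different nodes are distinct vectors. So all the arrivals at the root on one chain have the same $\tau$, and $\tau$ defines an invariant Borel function on $\Lambda$. The preimage of a null subset of $[-1,1]$ is swept out by a null subset of the cross-section, and so it is null.

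\emph{Property (3).} Along each link, varying $x$ gives a normal Jacobi field. It is parallel in the flat regions, and it has no zero in $T$ by Lemma \ref{telescope}(1). Every link maps $x$ to $\pm x+\mathrm{const}$. So along a bi-infinite chain these fields join into one solution $J$ of the Jacobi equation, with no zero. We have $|J|=\mu_{n_0}$ for at least one unit of time after each arrival at the root.

By Poincar\'e recurrence, almost every orbit in $\Lambda$ has infinitely many such arrivals in both directions of time. Then $\int J^{-2}$ diverges at both ends, and
$$J(t)\,\frac{\int_t^TJ^{-2}}{\int_0^TJ^{-2}}\longrightarrow J(t)\qquad\text{as }T\to\pm\infty .$$
Thus $J$ spans both Green bundles. Since $(|J|,J')$ returns to $(\mu_{n_0},0)$ at arbitrarily large times, the Lyapunov exponent of $J$ is zero. The two exponents transverse to the flow have sum zero, so all exponents vanish.

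\emph{Property (4).} Let $U=\{K<0\}\setminus\hat Z$, and let $\mathcal R$ be the set of vectors whose geodesics meet $U$. It is open, invariant and nonempty, and it is disjoint from $\Lambda$ by Proposition \ref{links}. It is dense because the geodesic flow of a closed surface of genus at least two without conjugate points is transitive \cite{Eb}.

Apply \eqref{e:green} to a vector based in $U$, extending $f$ by zero before time $-T$. A short final interval, on which $K<0$, contributes at least a positive constant independent of $T$. The rest contributes a nonnegative amount, as in Lemma \ref{index}. So $r^u>0$, and likewise $r^s<0$. The Wronskian of $J^u$ and $J^s$ is constant, so $r^u-r^s>0$ on all of $\mathcal R$.

By Birkhoff's theorem, the time average of $r^u-r^s$ is positive almost everywhere on $\mathcal R$. This average is the exponential growth rate of $J^u/J^s$. As $r^u$ and $r^s$ are bounded, the two transverse exponents are distinct. Their sum is zero, so one of them is positive.
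\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Attach a Euclidean half-strip, at right angles, to each edge of $\partial N$. At each vertex, join the two adjacent half-strips by an infinite flat sector of angle greater than $\pi$. Choose these angles so that their sum around each boundary component is not in $2\pi\mathbb Z$. All vertices now have angle greater than $2\pi$. Pass to the double cover obtained by cutting along an arc between the two centres of folds, and round the cone points as above. The result is a complete smooth surface, and by Lemma \ref{index} it has no conjugate points.

Each end is flat, and its holonomy is a Euclidean motion with nontrivial rotation part. Under the developing map, the distance to the fixed point of this motion is a well defined function on the end. Beyond a uniform distance, it increases strictly along the half-lines that rule the half-strips and the sectors. Its large level sets are therefore simple closed curves, locally isometric to round circles. Cut off each end along such a curve. The remaining compact surface has strictly convex boundary. It contains the lifts of the chains of Proposition \ref{survive}, whose tangent vectors have positive measure.
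\end{proof}

Our method gives no example of small genus, and the function $u$ is not analytic. Also, the stable Jacobi field $J$ above takes each of the values $\mu_n$, so it is unbounded. Our surfaces therefore do not have the bounded asymptote property assumed in \cite{Wu2}. This leaves the following part of Question \ref{Q}.

\begin{question}
Let $M$ be a closed surface of genus at least two without conjugate points. Is its geodesic flow ergodic if the metric is real analytic, or if it has bounded asymptote?
\end{question}

\end{document}
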